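\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}

\title{Exact Sparse Representation Recovery by\\
Semidefinite Programming in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study whether total variation regularized problems for measures on the
$d$-dimensional torus are solved exactly by their standard semidefinite
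relaxation, whose unknown is a multilevel Toeplitz matrix indexed by the
frequencies up to the cutoff $N$. This is classical for $d=1$. For $d\ge2$ the
relaxation has been in use for more than a decade without such a guarantee.
We prove that for separated spikes it is exact in every dimension, at its lowest
order and in the presence of noise. The key result says that a dual certificate
which is uniformly close to a positive definite kernel around each spike admits a
sum-of-squares representation with no increase in degree. We call this hypothesis
the Local Profile Condition. For deconvolution with a tapered window, we deduce
that if $n$ complex spikes are separated by $C/N$, then the semidefinite program
has a unique solution, of rank $n$, which encodes the unique minimizer of the
Beurling LASSO. This minimizer has exactly $n$ spikes, with errors linear in the
regularization parameter. The constants do not depend on $n$, $N$ or the dynamic
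range. The ideal low-pass filter is covered at the cost of a factor
$(1+\log n)^d$ in the separation. Three examples follow: noiseless recovery at
the explicit separation $\sqrt{8d}/(N-1)$, recovery under white noise, and
recovery from $O(n\log(2n)\log N)$ random Fourier samples with arbitrary phases.
\end{abstract}

\section{Introduction}

This paper deals with the recovery of a sparse complex measure
$u_0=\sum_{j=1}^n c_j^0\delta_{x_j^0}$ on $\T^d=\R^d/\Z^d$ from measurements
$Ku_0=A\hat u_0$. Here $\hat u_0$ is the vector of Fourier coefficients of $u_0$
in $\Omega=\{-N,\dots,N\}^d$, and $A$ is a linear map into a Hilbert space $Y$.
Given noisy data $y=Ku_0+w$, one estimates $u_0$ by the Beurling LASSO
\begin{equation}\label{Pl}
\min_{u\in M(\T^d)}\ \tfrac12\|Ku-y\|_Y^2+\lambda\|u\|_M ,
\tag{$\mathcal P_\lambda(y)$}
\end{equation}
where $\|\cdot\|_M$ is the total variation norm. For exact data one solves
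\begin{equation}\label{Ph}
\min_{u\in M(\T^d):\ Ku=y}\ \|u\|_M .
\tag{$\mathcal P_h(y)$}
\end{equation}

Cand\`es and Fernandez-Granda \cite{CFG} proved that \ref{Ph} recovers spikes
separated by a multiple of $1/N$ in dimensions one and two. Duval and Peyr\'e
\cite{DP} showed that, under a non-degenerate source condition, the solution of
\ref{Pl} still has exactly $n$ spikes when the noise is small. Carioni and Del
Grande \cite{CDG} called this property \emph{exact sparse representation
recovery} and studied it for general convex regularizers, with extreme points in
place of Dirac masses. Quantitative versions are given in \cite{LT} for $d=1$ and
in \cite{PKP1} for several dimensions. All these results describe the minimizer
of an infinite-dimensional problem. They do not say whether that minimizer, with
its exact number of atoms, is the output of a finite convex program. Restricting
to a grid does not achieve this, since spikes then split \cite{DP}.

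The standard finite substitute for \ref{Pl} is the semidefinite program
\begin{equation}\label{Sl}
\min_{z,R,\tau}\ \tfrac12\|Az-y\|_Y^2+\tfrac\lambda2(R_{00}+\tau)
\quad\text{subject to}\quad
\begin{pmatrix}R&z\\ z^*&\tau\end{pmatrix}\succeq0 ,
\tag{$\mathcal S_\lambda(y)$}
\end{equation}
where $z\in\C^\Omega$ and $R\in\C^{\Omega\times\Omega}$ is multilevel Toeplitz,
that is, $R_{\omega\omega'}$ depends only on $\omega-\omega'$. For $d=1$ it is
equivalent to \ref{Pl} by the theorems of Carath\'eodory and Fej\'er--Riesz
\cite{CFG,TBSR,BTR}. For $d\ge2$ that argument fails. Nonnegative trigonometric
polynomials need not be sums of squares of the natural degree, and positive
semidefinite multilevel Toeplitz matrices need not come from measures
\cite{Rudin}.

Chi and Chen \cite{ChiChen} used the relaxation in dimension two as an
approximation, while their recovery theorem concerns \ref{Ph}. Hierarchies of
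larger programs, of which \ref{Sl} is the first member, were developed in
\cite{Xu,DGHL,CDP}. They come with a posteriori tests of exactness. As pointed out
in \cite{DGHL}, no a priori bound on the necessary order was available even for
two-dimensional Fourier data. The Vandermonde decomposition of \cite{YXS} is also
an a posteriori test, and it needs rank at most $2N$, whereas separated sets can
have of the order of $N^d$ points. General results on sums of squares give finite
convergence at an unspecified order \cite{Nie}, convergence rates \cite{BR}, or
degree bounds in terms of a positivity margin \cite{ZG}, which is zero here.
Cosse \cite{Cosse} sought a decomposition that avoids the Fej\'er--Riesz theorem
for $d=1$. His result assumes a separation growing with $n$ and a spectral
estimate that is supported numerically. Other tractable methods, such as Hankel
matrix completion \cite{ChenChi}, have their own guarantees but do not solve
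\ref{Pl}. To our knowledge, the exactness of \ref{Sl} under a separation
condition has remained open for $d\ge2$, with or without noise.

We answer this question affirmatively. Let $S=\{x_1,\dots,x_n\}$ be separated by a
large multiple of $1/N$, and let $s_j$ be unimodular numbers. We say that a
trigonometric polynomial $\eta$ of degree $N$ satisfies the \emph{Local Profile
Condition} if
\begin{itemize}
\item[$(i)$] $\eta(x_j)=s_j$ and $\re(\bar s_j\nabla\eta(x_j))=0$ for every $j$;
\item[$(ii)$] on the Voronoi cell of $x_j$, $\eta$ is within a small constant of
$s_jk(\cdot-x_j)$, where $k$ is a positive definite kernel of width $1/N$.
\end{itemize}
Theorem~\ref{thm:profile} shows that $1-|\eta|^2$ is then a sum of squares of
polynomials of the \emph{same} degree $N$. The constants are independent of $n$
and $N$, and the statement does not involve $K$. This matters under noise, because
the dual certificate of \ref{Pl} is dictated by the data and cannot be designed to
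be a sum of squares.

Our main result, Theorem~\ref{thm:main}, applies this to convolution operators.
Suppose that the spikes are separated by $C/N$, with an additional factor
$(1+\log n)^d$ if the window is not tapered, and that
\[
\|K_*w\|_\infty\le\alpha\lambda,\qquad 0<\lambda\le\lambda_0\min_j|c_j^0| .
\]
Then \ref{Sl} has a unique solution, its matrix $R$ has rank $n$, and it encodes
the unique solution $\sum_{j=1}^n c_j\delta_{x_j}$ of \ref{Pl}. Moreover,
$|c_j-c_j^0|\le2\lambda$ and $|x_j-x_j^0|\le\lambda/(N|c_j^0|)$. The constants
$C,\alpha,\lambda_0$ depend only on the dimension and the window.

The proof rests on two constructions. The first is a partition of unity by sums of
squares of low degree that interpolates $S$ exactly. It lets us localize the
functionals that appear in the relaxation. The second deals with perturbations of
full degree, which leave no room for further multiplications. We cut their
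spectrum into $2^d$ overlapping boxes and correct each piece so that it vanishes
on $S$. The squared modulus of each piece then has degree $5N/4$ instead of $2N$.
Several tools are borrowed, and they are credited where they are used.

We end with three examples. For noiseless low-pass data we obtain exactness at the
explicit separation $\sqrt{8d}/(N-1)$. Under white noise, the program locates the
spikes at the Cram\'er--Rao rate up to a factor $\sqrt{\log N}$. Finally, we prove
that the program used in \cite{ChiChen} recovers any fixed separated measure from
a nearly linear number of random samples, in every dimension.

\subsection{Outline of the paper}
Section~\ref{sec:not} fixes the notation. Section~\ref{sec:min} describes the
relaxations and their optimality conditions. Section~\ref{sec:loc} contains the
localization estimates and the Local Profile Condition. The main theorem is proved
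in Section~\ref{sec:main}, and the examples are treated in Section~\ref{sec:ex}.
Elementary kernel estimates are collected in the appendix.

\section{Notations and Preliminaries}\label{sec:not}

For $x\in\T^d$ and $\omega\in\Z^d$ we write $|x|=\max_l\operatorname{dist}(x_l,\Z)$
and $|\omega|=\max_l|\omega_l|$. The Euclidean norm is $|\cdot|_2$, and
$e_1,\dots,e_d$ is the canonical basis. A set $S\subset\T^d$ is
\emph{$\Delta$-separated}, where $0<\Delta\le1/2$, if $|x-x'|\ge\Delta$ for all
distinct $x,x'\in S$. We put $\chi_\omega(x)=e^{2\pi i\omega\cdot x}$,
$D=N^{-1}\nabla$ and
\[
\cT_L=\operatorname{span}\{\chi_\omega:|\omega|\le L\}\qquad(L\ge0\text{ real}).
\]
The Fourier coefficients of a measure are $\hat u(\omega)=\int\bar\chi_\omega\,du$.
For $f\in\cT_N$ and $z\in\C^\Omega$ let
$\langle f,z\rangle=\sum_\omega\overline{\hat f(\omega)}z_\omega$, so that
$\langle f,\hat u\rangle=\int\bar f\,du$. For $p\in Y$, the polynomial
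$K_*p\in\cT_N$ is defined by $\langle K_*p,z\rangle=(Az,p)_Y$.

The letters $C,c$ denote positive constants that may change from line to line.
They depend only on $d$ and, when these are present, on the parameter $\beta$ or
the window $W$ introduced below. We use three standard facts.
\begin{itemize}
\item[(F1)] Bernstein's inequality: $\|\partial_lf\|_\infty\le2\pi L\|f\|_\infty$
for $f\in\cT_L$.
\item[(F2)] By (F1), there is a grid of at most $(CN)^d$ points on which
$\max|f|\ge\|f\|_\infty/2$ for every $f\in\cT_N$.
\item[(F3)] If $\mu:\R\to\R$ is Lipschitz with compact support, then
$\hat\mu\in L^1(\R)$. For every $t>0$ and $l$, the multiplier
$\chi_\omega\mapsto\mu(\omega_l/t)\chi_\omega$ is an integral of translations
against $\hat\mu$. Hence its norm for $\|\cdot\|_\infty$ is at most
$\|\hat\mu\|_{L^1}$.
\end{itemize}

\begin{definition}[Pseudo-measure]
A \emph{pseudo-measure} is a linear map $\ell:\cT_{2N}\to\C$ such that
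$\ell(|f|^2)\ge0$ for all $f\in\cT_N$. It is \emph{carried by}
$S=\{x_1,\dots,x_n\}$ if there are $m_j\ge0$ with $\ell(f)=\sum_jm_jf(x_j)$ for all
$f\in\cT_{2N}$.
\end{definition}

The formula $R_{\omega\omega'}=\ell(\chi_{\omega'-\omega})$ identifies
pseudo-measures with positive semidefinite multilevel Toeplitz matrices, and
$R_{00}=\ell(1)$. The form $\ell(f\bar g)$ on $\cT_N$ satisfies the
Cauchy--Schwarz inequality. Its seminorm $\|f\|_\ell=\ell(|f|^2)^{1/2}$ depends
only on $|f|$.

\begin{definition}[Admissible kernel]
A \emph{kernel} is a trigonometric polynomial $k$ with $k(0)=1$ whose Fourier
coefficients are nonnegative and even. Given $0<\beta\le1/2$, a kernel
$k\in\cT_N$ is \emph{$\beta$-admissible} if
\[
\hat k(\omega)\ge\beta N^{-d}\ \text{ for }|\omega|\le\beta N,\qquad
\hat k\le\beta^{-1}N^{-d},\qquad
|k(x)|\le(\beta N|x|)^{-1}\ \text{ for }x\ne0 .
\]
\end{definition}

A kernel is real and satisfies $|k|\le1$ and $\nabla k(0)=0$. For nonnegative
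weights $a_\omega$ with sum one we have
\begin{equation}\label{eq:var}
1-\Big|\sum_\omega a_\omega\chi_\omega\Big|^2
=\frac12\sum_{\omega,\omega'}a_\omega a_{\omega'}|\chi_\omega-\chi_{\omega'}|^2 .
\end{equation}

\section{Minimization Problems}\label{sec:min}

We write the unknowns of \ref{Sl} as $(z,\ell,\tau)$, and call such a triple
\emph{feasible} if it satisfies the matrix inequality. The relaxation of \ref{Ph}
is
\begin{equation}\label{Sh}
\min\ \tfrac12(\ell(1)+\tau)\quad\text{over feasible }(z,\ell,\tau)
\text{ with }Az=y .
\tag{$\mathcal S_h(y)$}
\end{equation}
The \emph{lift} of a measure $u$ is the triple $(\hat u,|u|,\|u\|_M)$, where $|u|$
acts on $\cT_{2N}$ by integration. It is feasible, because the quadratic form of
its matrix at $(f,a)\in\cT_N\times\C$ is $\int|f+a\frac{du}{d|u|}|^2\,d|u|$. The
relaxed objective at the lift equals the original objective at $u$.

\subsection{Dual certificates and optimality conditions}

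\begin{definition}[Semidefinite certificate]
Let $S=\{x_1,\dots,x_n\}$ and $|s_j|=1$. A polynomial $\eta\in\cT_N$ is a
\emph{semidefinite certificate} for $(S,s)$ if $\eta(x_j)=s_j$ for all $j$, and
every pseudo-measure satisfies $\ell(|\eta|^2)\le\ell(1)$, with equality only if
$\ell$ is carried by $S$.
\end{definition}

The cone of sums of squared moduli of elements of $\cT_N$ is closed. By
separation, the inequality in the definition says that $1-|\eta|^2$ lies in this
cone. We shall work directly with the inequality.

\begin{proposition}\label{prop:opt}
Let $u=\sum_{j=1}^nc_j\delta_{x_j}$ with $c_j\ne0$, and put $s_j=c_j/|c_j|$.
Suppose that the vectors $K\delta_{x_j}$ are linearly independent and that
$\eta=K_*p$ is a semidefinite certificate for $(S,s)$.
\begin{itemize}
\item[(a)] If $y=Ku$, then $u$ is the unique solution of \ref{Ph}, and its lift is
the unique solution of \ref{Sh}.
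\item[(b)] If $y=Ku+\lambda p$ with $\lambda>0$, then $u$ is the unique solution
of \ref{Pl}, and its lift is the unique solution of \ref{Sl}.
\end{itemize}
In both cases the matrix $R$ of the solution has rank $n$.
\end{proposition}

\begin{proof}
Testing the matrix inequality with $(\eta,-1)$ gives, for every feasible triple,
\begin{equation}\label{eq:weak}
\re(Az,p)=\re\langle\eta,z\rangle\le\tfrac12\big(\ell(|\eta|^2)+\tau\big)
\le\tfrac12\big(\ell(1)+\tau\big).
\end{equation}
Also $(Ku,p)=\|u\|_M$. In case (a) the objective is therefore at least $\|u\|_M$.
In case (b) it is at least
\[
\tfrac12\|Az-y\|^2+\lambda\re(Az,p)
=\tfrac12\|Az-Ku\|^2+\tfrac12\|Ku-y\|^2+\lambda\|u\|_M .
\]
In both cases the lift of $u$ is optimal, and every solution satisfies $Az=Ku$
with equality throughout \eqref{eq:weak}.

For such a solution, $\ell=\sum_jm_j\delta_{x_j}$ with $m_j\ge0$, and $(\eta,-1)$
lies in the kernel of the positive semidefinite matrix. Thus
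$z_\omega=\ell(\bar\chi_\omega\eta)=\sum_jm_js_j\bar\chi_\omega(x_j)$ and
$\tau=\sum_jm_j$. Since $Az=Ku$, linear independence gives $m_js_j=c_j$. So the
solution is the lift of $u$. Its matrix is
$R=\sum_j|c_j|\hat\delta_{x_j}\hat\delta_{x_j}^{\,*}$, which has rank $n$.

It follows that $u$ solves the original problem, and that any other solution $u'$
has the same lift. In particular, $\int(1-|\eta|^2)\,d|u'|=0$. Taking
$\ell=\delta_x$ shows that $|\eta(x)|\le1$, with equality only if $\delta_x$ is
carried by $S$. Testing with $\sum_l|\chi_{e_l}-\chi_{e_l}(x)|^2$ shows that this
forces $x\in S$. Hence $u'$ is supported in $S$, and $Ku'=Ku$ gives $u'=u$.
\end{proof}

\section{Localized properties of pseudo-measures}\label{sec:loc}

In this section $S=\{x_1,\dots,x_n\}$ is $\Delta$-separated, $|s_j|=1$, $\ell$ is
an arbitrary pseudo-measure, and
\[
M=\sqrt{8d}/\Delta .
\]
We begin with the partition of unity. Its proof combines an Ingham inequality,
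obtained from a Dirichlet eigenfunction as in \cite{BKL}, with the polynomial
$4t(1-t)$ familiar from amplitude amplification \cite{BHMT}.

\begin{lemma}\label{lem:part}
There are $\varphi_0,\dots,\varphi_n\in\cT_M$ with $\sum_{j=0}^n\varphi_j=1$ and
$\varphi_j(x_i)=\delta_{ij}$ for $0\le j\le n$ and $1\le i\le n$, such that
$\varphi_j=\sum_{\sigma\in\Sigma_j}\sigma^2$ for finite families $\Sigma_j$ of real
polynomials in $\cT_{M/2}$.
\end{lemma}

\begin{proof}
Let $h$ be the multiple of $\prod_l\cos(\pi x_l/\Delta)$ on $\{|x|<\Delta/2\}$,
extended by zero, with $\|h\|_{L^2}=1$. Then $h\in H^1(\T^d)$ and
$\|\nabla h\|_{L^2}^2=d\pi^2/\Delta^2$. Let $\Pi$ be the orthogonal projection onto
the frequencies $|\omega|_2\le M/4$. For $t\in\R^n$ put $g=\sum_jt_jh(\cdot-x_j)$.
The summands have essentially disjoint supports, so $\|g\|_{L^2}=|t|_2$ and
\[
\|g-\Pi g\|_{L^2}^2\le\frac{\|\nabla g\|_{L^2}^2}{4\pi^2(M/4)^2}
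=\frac{4d}{\Delta^2M^2}|t|_2^2=\frac12|t|_2^2 .
\]
Consider the unit vectors $a(x)=\Pi h(\cdot-x)/\|\Pi h\|_{L^2}$ in the real range
of $\Pi$. Their coordinates are real elements of $\cT_{M/4}$ as functions of $x$.
Since $\|\Pi h\|_{L^2}\le1$, the Gram matrix $G$ of $a(x_1),\dots,a(x_n)$ satisfies
$G\succeq I/2$.

Let $b_1,\dots,b_n$ be the dual basis in the span of these vectors. Its Gram matrix
is $G^{-1}\preceq2I$, and hence $\sum_jb_j\otimes b_j\preceq2I$. Define
\[
\psi_j(x)=2^{-1/2}(b_j,a(x)),\qquad\vartheta=\sum_{j=1}^n\psi_j^2 .
\]
Then $1-\vartheta=(a,(I-\frac12\sum_jb_j\otimes b_j)a)$ is a sum of squares of real
elements of $\cT_{M/4}$. Moreover, $\psi_j(x_i)^2=\delta_{ij}/2$ and
$\vartheta(x_i)=1/2$. The polynomials
\[
\varphi_0=(1-2\vartheta)^2,\qquad\varphi_j=4(1-\vartheta)\psi_j^2\quad(1\le j\le n)
\]
have all the required properties.
\end{proof}

Since $0\le\varphi_j\le1$, we also have $\nabla\varphi_j(x_i)=0$. Suppose now that
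$N\ge M$, and fix a kernel $\kappa\in\cT_{N-M}$. With
$\kappa_j=\kappa(\cdot-x_j)$, define
\begin{equation}\label{eq:q}
q=\sum_{j=1}^ns_j\varphi_j\kappa_j\in\cT_N,\qquad
\rho=\varphi_0+\sum_{j=1}^n\varphi_j(1-\kappa_j^2).
\end{equation}
Then $|q|\le1$, $q(x_j)=s_j$ and $\nabla q(x_j)=0$. For $f\in\cT_{N-M/2}$ and
$1\le j\le n$ we introduce the localized seminorm
\[
\|f\|_j^2=\ell\big(\varphi_j|f(\cdot-x_j)|^2\big)
=\sum_{\sigma\in\Sigma_j}\|\sigma f(\cdot-x_j)\|_\ell^2 ,
\]
which again depends only on $|f|$. By \eqref{eq:var},
\begin{equation}\label{eq:rho}
\ell(\rho)=\ell(\varphi_0)+\sum_{j=1}^n\rho_j,\qquad
\rho_j=\frac12\sum_{\omega,\omega'}\hat\kappa(\omega)\hat\kappa(\omega')
\|\chi_\omega-\chi_{\omega'}\|_j^2 ,
\end{equation}
and all these terms are nonnegative. The next lemma shows that $\ell(\rho)$
measures how far $\ell$ is from being carried by $S$. Its second part is an
argument of flat extension type, in the spirit of \cite{CF}.

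\begin{lemma}\label{lem:model}
We have $\ell(1)-\ell(|q|^2)\ge\ell(\rho)\ge0$. If $\hat\kappa$ is positive at
$0,e_1,\dots,e_d$ and $\ell(\rho)=0$, then $\ell$ is carried by $S$.
\end{lemma}

\begin{proof}
Put $g_0=0$ and $g_j=s_j\kappa_j$. Since the $\varphi_j$ sum to one,
\[
1-|q|^2=\rho+\sum_{0\le i<j\le n}\varphi_i\varphi_j|g_i-g_j|^2 .
\]
The last sum consists of the terms $|\sigma\sigma'(g_i-g_j)|^2$ with
$\sigma\in\Sigma_i$ and $\sigma'\in\Sigma_j$, and
$\sigma\sigma'(g_i-g_j)\in\cT_N$. This proves the inequality.

For the second claim, note that $N\ge M+1$. Let $Z=\{f\in\cT_N:\|f\|_\ell=0\}$.
This is a subspace, orthogonal to $\cT_N$ for the form $\ell(f\bar g)$. If $f\in Z$
and $\chi_\omega f\in\cT_N$, then $\chi_\omega f\in Z$. Let $\chi$ be one of the
characters $\chi_{\pm e_l}$. By \eqref{eq:rho}, $Z$ contains every
$\sigma\in\Sigma_0$, and it contains $\sigma(\chi-\chi(x_j))$ for
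$\sigma\in\Sigma_j$, $j\ge1$. Multiplying by $\sigma$, one character at a time,
and summing, we get
\begin{equation}\label{eq:ker}
\varphi_0\in Z,\qquad\varphi_j(\chi-\chi(x_j))\in Z\quad(1\le j\le n).
\end{equation}
Set $f_\omega=\chi_\omega-\sum_{j\ge1}\chi_\omega(x_j)\varphi_j$. Then
$f_0=\varphi_0\in Z$. If $\omega$ and $\omega\pm e_l$ lie in $\Omega$, then
$\chi f_\omega\in\cT_N$ and
\[
f_{\omega\pm e_l}=\chi f_\omega
+\sum_{j\ge1}\chi_\omega(x_j)\varphi_j(\chi-\chi(x_j)).
\]
By induction, $f_\omega\in Z$ for all $\omega\in\Omega$. Therefore
$\ell(f\bar g)=\sum_{i,j\ge1}f(x_i)\overline{g(x_j)}\,\ell(\varphi_i\varphi_j)$ for
$f,g\in\cT_N$. By \eqref{eq:ker}, $\ell(\chi\varphi_i\varphi_j)$ equals both
$\chi(x_i)\ell(\varphi_i\varphi_j)$ and $\chi(x_j)\ell(\varphi_i\varphi_j)$. Hence
$\ell(\varphi_i\varphi_j)=0$ for $i\ne j$. As the products $f\bar g$ span
$\cT_{2N}$, we conclude that $\ell=\sum_j\ell(\varphi_j^2)\delta_{x_j}$.
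\end{proof}

Thus $q$ is a semidefinite certificate. Our next goal is to show that this property
survives perturbations that are small in the uniform norm. For the next three
lemmas we assume that, for some $0<\beta\le1/2$,
\begin{equation}\label{eq:standing}
M\le N/8,\qquad\beta N\ge16,\qquad
\hat\kappa(\omega)\ge\beta N^{-d}\ \text{ for }|\omega|\le\beta N .
\end{equation}
The first lemma says that, below the top degree, $\ell$ is bounded like a measure.
It uses the inverse kernel technique of \cite{FF,BR}.

\begin{lemma}\label{lem:room}
For $f,g\in\cT_{N/8}$ and $h\in\cT_{3N/2}$ we have
$|\ell(f\bar gh)|\le C\|h\|_\infty\|f\|_\ell\|g\|_\ell$.
\end{lemma}

\begin{proof}
Let $L=\lfloor7N/8\rfloor$ and $F=(2L+1)^{-d/2}\sum_{|\omega|\le L}\chi_\omega$.
The Fej\'er kernel $|F|^2$ has Fourier coefficients
$\prod_l(1-|\omega_l|/(2L+1))_+$. Since $N\ge8$, we have $2L+1\ge13N/8$, so
$|\omega_l|/(2L+1)\le12/13$ on the spectrum of $h$. Apply (F3) in each coordinate
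with a function $\mu$ that equals $1/(1-|\xi|)$ for $|\xi|\le12/13$. This gives
$h=|F|^2*h'$ with $\|h'\|_\infty\le C\|h\|_\infty$. Writing $F_y=F(\cdot-y)$, we
have $fF_y,gF_y\in\cT_N$, and so
\[
|\ell(f\bar gh)|=\Big|\int h'(y)\,\ell\big(fF_y\overline{gF_y}\big)\,dy\Big|
\le\|h'\|_\infty\int\|fF_y\|_\ell\|gF_y\|_\ell\,dy .
\]
Since $\int|F_y|^2dy\equiv1$, we have $\int\|fF_y\|_\ell^2dy=\|f\|_\ell^2$, and
likewise for $g$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:second}
If $h\in\cT_{3N/2}$ and $\nabla h$ both vanish on $S$, then
$|\ell(h)|\le C\|h\|_\infty\,\ell(\rho)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:room} with $f=g=\sigma\in\Sigma_0$ gives
$|\ell(\varphi_0h)|\le C\|h\|_\infty\ell(\varphi_0)$. By \eqref{eq:rho}, it remains
to prove $|\ell(\varphi_jh)|\le C\|h\|_\infty\rho_j$ for $j\ge1$. After a
translation we may assume $x_j=0$.

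We first claim that
\begin{equation}\label{eq:char}
\|\chi_\nu-1\|_j^2\le C\rho_j\qquad\text{for }|\nu|\le\beta N/2 .
\end{equation}
Indeed, for $|\omega|,|\omega'|\le\beta N/2$,
\[
\|\chi_\nu-1\|_j^2=\|\chi_{\omega+\nu}-\chi_\omega\|_j^2
\le2\|\chi_{\omega+\nu}-\chi_{\omega'}\|_j^2+2\|\chi_{\omega'}-\chi_\omega\|_j^2 .
\]
There are at least $(\beta N/2)^{2d}$ such pairs $(\omega,\omega')$. By
\eqref{eq:rho} and \eqref{eq:standing}, the sum of the right-hand side over them is
at most $8\beta^{-2}N^{2d}\rho_j$. This proves \eqref{eq:char}.

Next, let $B=\lfloor\beta N/16\rfloor$, so that $\beta N/32\le B\le N/32$. Put
$Q=\{0,\dots,B-1\}^d$ and
\[
b=B^{-d}\sum_{\omega\in Q}\chi_\omega,\qquad v_l=B(\chi_{e_l}-1).
\]
The polynomials $bv_l$ and $b\bar v_l$ lie in $\cT_B$ and have the same modulus.
Summing the geometric series in the $l$-th coordinate shows that $bv_l$ is an
average of polynomials $\chi_\omega(\chi_{Be_l}-1)\in\cT_B$. By \eqref{eq:char},
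\begin{equation}\label{eq:bv}
\|bv_l\|_j^2=\|b\bar v_l\|_j^2\le C\rho_j,\qquad
\|\chi_\omega-\chi_{\omega'}\|_j^2\le C\rho_j\quad(\omega,\omega'\in Q).
\end{equation}

We now divide $h$ by the $v_l$. For $f\in\cT_{3N/2}$ define
\[
\Gamma_lf(x)=\frac{f(x_1,\dots,x_l,0,\dots,0)-f(x_1,\dots,x_{l-1},0,\dots,0)}{v_l(x)},
\]
where $x_1,\dots,x_l$ here denote the coordinates of $x$. The numerator vanishes
when $x_l=0$, so $\Gamma_lf\in\cT_{3N/2}$. By (F1) and
$|v_l(x)|\ge4B\operatorname{dist}(x_l,\Z)$, we have
$\|\Gamma_lf\|_\infty\le C\|f\|_\infty$. Furthermore,
\[
f=f(0)+\sum_lv_l\Gamma_lf,\qquad\Gamma_lf(0)=\frac{\partial_lf(0)}{2\pi iB}.
\]
Since $h(0)=0$ and $\nabla h(0)=0$, two applications give
$h=\sum_{l,l'}v_lv_{l'}h_{ll'}$, where $h_{ll'}=\Gamma_{l'}\Gamma_lh\in\cT_{3N/2}$
and $\|h_{ll'}\|_\infty\le C\|h\|_\infty$. We write $h=|b|^2h+(1-|b|^2)h$ and use
\eqref{eq:var} to obtain
\[
\varphi_jh=\sum_{\sigma\in\Sigma_j}\Big[\sum_{l,l'}
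(\sigma bv_l)\overline{(\sigma b\bar v_{l'})}\,h_{ll'}
+\frac1{2B^{2d}}\sum_{\omega,\omega'\in Q}
|\sigma(\chi_\omega-\chi_{\omega'})|^2h\Big].
\]
As $M/2+B\le N/8$, Lemma~\ref{lem:room} applies to every term. Summing over
$\sigma$ with the Cauchy--Schwarz inequality and using \eqref{eq:bv}, we get
$|\ell(\varphi_jh)|\le C\|h\|_\infty\rho_j$.
\end{proof}

Lemma~\ref{lem:second} does not apply to $|f|^2$ when $f$ has full degree $N$. The
following lemma removes this obstacle. It is the reason why the order of the
relaxation need not be increased.

\begin{lemma}\label{lem:first}
If $f\in\cT_N$ vanishes on $S$, then $\|f\|_\ell^2\le C\|f\|_\infty^2\,\ell(\rho)$.
\end{lemma}

\begin{proof}
Fix compactly supported Lipschitz functions $\mu_+,\mu_-$ with $\mu_++\mu_-=1$ on
$[-1,1]$, $\mu_+=0$ on $(-\infty,-1/4]$ and $\mu_-=0$ on $[1/4,\infty)$. For
$\epsilon\in\{+,-\}^d$ let
\[
f_\epsilon=\sum_\omega\Big(\prod_l\mu_{\epsilon_l}(\omega_l/N)\Big)
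\hat f(\omega)\chi_\omega,\qquad
g_\epsilon=f_\epsilon-\sum_{j=1}^nf_\epsilon(x_j)\varphi_j .
\]
By (F3), $\|g_\epsilon\|_\infty\le2\|f_\epsilon\|_\infty\le C\|f\|_\infty$. Each
$g_\epsilon$ vanishes on $S$. Since $\sum_\epsilon f_\epsilon=f$ vanishes on $S$,
we also have $\sum_\epsilon g_\epsilon=f$.

Because $M\le N/4$, the spectrum of $g_\epsilon$ lies in a product of intervals,
each equal to $[-N/4,N]$ or $[-N,N/4]$. Hence $|g_\epsilon|^2\in\cT_{5N/4}$, and
this polynomial vanishes on $S$ together with its gradient. Lemma~\ref{lem:second}
gives $\|g_\epsilon\|_\ell^2\le C\|f\|_\infty^2\ell(\rho)$. The claim follows from
the triangle inequality for $\|\cdot\|_\ell$.
\end{proof}

\subsection{Local Profile Condition}

\begin{definition}[Local Profile Condition]
A polynomial $\eta\in\cT_N$ satisfies the \emph{Local Profile Condition} for
$(S,s)$, with kernel $k$ and tolerance $\theta$, if
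\begin{itemize}
\item[$(i)$] $\eta(x_j)=s_j$ and $\re(\bar s_j\nabla\eta(x_j))=0$ for
$j=1,\dots,n$;
\item[$(ii)$] $|\eta(x)-s_jk(x-x_j)|\le\theta$ whenever $x_j$ is a point of $S$
nearest to $x$.
\end{itemize}
\end{definition}

\begin{remark}
Condition $(i)$ holds for every dual certificate, since $|\eta|^2$ is maximal on
$S$. Condition $(ii)$ replaces both the strict inequality off the support and the
second-order hypothesis in the source conditions of \cite{DP,CDG}. It is more
restrictive than those hypotheses, but it involves no derivatives.
\end{remark}

\begin{theorem}\label{thm:profile}
For every $d\ge1$ and $0<\beta\le1/2$ there is $c_*>0$ with the following property.
Let $S$ be $\Delta$-separated with $N\Delta\ge1/c_*$. If $\eta\in\cT_N$ satisfies
the Local Profile Condition for $(S,s)$ with a $\beta$-admissible kernel $k$ and
tolerance $c_*$, then $\eta$ is a semidefinite certificate for $(S,s)$.
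\end{theorem}

\begin{proof}
We have $M/N\le\sqrt{8d}\,c_*$ and $N\ge2/c_*$. The total weight $\iota$ of
$\hat k$ on $\{|\omega|>N-M\}$ is at most $CM/N$. For small $c_*$ we may delete
these frequencies and divide by $1-\iota$. This produces a kernel
$\kappa\in\cT_{N-M}$ that satisfies \eqref{eq:standing} and
$\|k-\kappa\|_\infty\le2\iota$. Define $q$ and $\rho$ by \eqref{eq:q}.

Let $x_j$ be a point of $S$ nearest to $x$. Then
\[
|q(x)-s_jk(x-x_j)|\le2\iota+(1-\varphi_j(x))|k(x-x_j)|
+\sum_{i\ne0,j}\varphi_i(x)|k(x-x_i)| .
\]
By (F1), $1-\varphi_j(x)\le2\pi dM|x-x_j|$, so the decay of $k$ bounds the second
term by $CM/N$. For $i\ne j$ we have $|x-x_i|\ge\Delta/2$, so the third term is at
most $2/(\beta N\Delta)$. Together with $(ii)$, this shows that $r=\eta-q$
satisfies $\|r\|_\infty\le Cc_*$. By $(i)$, we have $r(x_j)=0$ and
$\re(\bar s_j\nabla r(x_j))=0$.

Split $q=q_1+q_2$ with $q_1=\sum_{j\ge1}s_j\varphi_j\in\cT_M$. Then
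$\|q_1\|_\infty\le1$ and $\|q_2\|_\infty\le2$, and $q_2\in\cT_N$ vanishes on $S$.
We have
\[
|\eta|^2-|q|^2=2\re(\bar q_1r)+2\re(\bar q_2r)+|r|^2 .
\]
The polynomial $\re(\bar q_1r)\in\cT_{N+M}$ vanishes on $S$ together with its
gradient, so Lemma~\ref{lem:second} applies to it. The other two terms are
controlled by the Cauchy--Schwarz inequality and Lemma~\ref{lem:first}. Therefore
\[
\big|\ell(|\eta|^2)-\ell(|q|^2)\big|
\le C\big(\|r\|_\infty+\|r\|_\infty^2\big)\ell(\rho)\le\tfrac12\ell(\rho)
\]
if $c_*$ is small enough. By Lemma~\ref{lem:model},
$\ell(1)-\ell(|\eta|^2)\ge\frac12\ell(\rho)\ge0$, and the left-hand side vanishes
only if $\ell$ is carried by $S$.
\end{proof}

\section{Exact Sparse Representation Recovery}\label{sec:main}

A \emph{window} is an even, nonnegative function $W\in C^{d+1}([-1,1]^d)$ with
$W(0)>0$. It is \emph{tapered} if its extension by zero belongs to
$C^{d+1}(\R^d)$. The window $W\equiv1$ gives the ideal low-pass filter. We define a
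kernel $k$ and an operator $K:M(\T^d)\to Y=\C^\Omega$ by
\begin{equation}\label{eq:K}
\hat k(\omega)=\frac{W(\omega/N)}{\sum_{\omega'\in\Omega}W(\omega'/N)},\qquad
Ku=\big(\hat k(\omega)^{1/2}\,\hat u(\omega)\big)_{\omega\in\Omega}.
\end{equation}
Then $K_*Ku=k*u$ and $\|K_*w\|_\infty\le\|w\|_Y$. The kernel has the envelope
\[
E(x)=\begin{cases}(1+N|x|)^{-d-1}&\text{if $W$ is tapered},\\
\prod_l(1+N\operatorname{dist}(x_l,\Z))^{-1}&\text{otherwise}.\end{cases}
\]
More precisely, Lemma~\ref{lem:app} shows that $k$ is $\beta$-admissible for some
$\beta=\beta(d,W)$, and that $|k|+|Dk|+|D^2k|\le CE$. It also shows that, for large
$N$, the matrix $H=-D^2k(0)$ satisfies $cI\preceq H\preceq CI$.

\begin{theorem}[Exact sparse representation recovery by semidefinite programming]
\label{thm:main}
For every $d\ge1$ and every window $W$ there are $C_0,\alpha,\lambda_0>0$ with the
following property. Let $K$ be given by \eqref{eq:K}. Let
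$u_0=\sum_{j=1}^nc_j^0\delta_{x_j^0}$, with $c_j^0\in\C\setminus\{0\}$, have
$\Delta$-separated support, where
\begin{equation}\label{eq:sep}
N\Delta\ge C_0\ \text{ if $W$ is tapered},\qquad
N\Delta\ge C_0(1+\log n)^d\ \text{ otherwise}.
\end{equation}
Let $y=Ku_0+w$, and suppose that
\begin{equation}\label{eq:noise}
0<\lambda\le\lambda_0\min_j|c_j^0|,\qquad\|K_*w\|_\infty\le\alpha\lambda .
\end{equation}
Then \ref{Sl} has a unique solution, and its matrix $R$ has rank $n$. This solution
is the lift of the unique solution $u$ of \ref{Pl}. The measure
$u=\sum_{j=1}^nc_j\delta_{x_j}$ has exactly $n$ atoms, and
\[
|c_j-c_j^0|\le2\lambda,\qquad|x_j-x_j^0|\le\frac{\lambda}{N|c_j^0|}
\qquad(j=1,\dots,n).
\]
\end{theorem}

\begin{proof}
We construct $u$ together with its certificate, following the primal--dual witness
strategy used in \cite{LT} for $d=1$. Put
\begin{equation}\label{eq:gamma}
\gamma=\sup_{x\in\T^d}\ \sum_{j:\,|x-x_j^0|\ge\Delta/4}E(x-x_j^0),\qquad
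\theta=\alpha+\lambda_0+\gamma .
\end{equation}
By \eqref{eq:sep} and Lemma~\ref{lem:app}, $\gamma\le C/C_0$. Thus $\theta$ is as
small as we wish if $\alpha$, $\lambda_0$ and $1/C_0$ are small. Below, $O(\theta)$
denotes a quantity bounded by $C\theta$.

Let $\mathcal U$ be the compact convex set of all $(a,\xi)\in\C^n\times(\R^d)^n$
with $|a_j|\le2$ and $|\xi_j|_2\le1$. For $(a,\xi)\in\mathcal U$ define
\[
c_j=c_j^0+\lambda a_j,\qquad x_j=x_j^0+h_j,\qquad
h_j=\frac{\lambda\xi_j}{N|c_j^0|},\qquad u=\sum_jc_j\delta_{x_j}.
\]
Then $c_j\ne0$, and the phases $s_j=c_j/|c_j|$ and $s_j^0=c_j^0/|c_j^0|$ differ by
$O(\theta)$. Also $|h_j|\le\lambda_0/N\le\Delta/8$, so the points $x_j$ are
$(3\Delta/4)$-separated. Let $p=(y-Ku)/\lambda$ and $\eta=K_*p$. Then
\[
\eta=\frac{K_*w}{\lambda}+\sum_jG_j,\qquad
G_j(x)=-a_jk(x-x_j)+\frac{c_j^0}{\lambda}\big[k(x-x_j+h_j)-k(x-x_j)\big].
\]
We estimate $G_j$ in two ways. Since $E$ changes by a bounded factor under shifts
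of size at most $1/N$, the mean value theorem gives
$|G_j(x)|+|DG_j(x)|\le CE(x-x_j^0)$. Taylor's formula and (F1) show that $G_j$
differs from
\[
L_j(x)=-a_jk(x-x_j)+s_j^0\,\xi_j\cdot Dk(x-x_j)
\]
by at most $C\lambda/|c_j^0|\le C\lambda_0$, and the same holds for $DG_j$ and
$DL_j$. By \eqref{eq:noise} and (F1), both $K_*w/\lambda$ and its derivative
$DK_*w/\lambda$ are bounded by $C\alpha$. Consequently,
\begin{equation}\label{eq:exp}
|\eta(x)-L_j(x)|+|D\eta(x)-DL_j(x)|\le C\theta
\quad\text{if }|x-x_i^0|\ge\Delta/4\text{ for all }i\ne j .
\end{equation}
This applies whenever $x_j$ is nearest to $x$ among the new points, because then
$|x-x_i|\ge3\Delta/8$ for $i\ne j$. At $x=x_j$ it gives
\[
\eta(x_j)=-a_j+O(\theta),\qquad D\eta(x_j)=-s_j^0H\xi_j+O(\theta).
\]

Consider the continuous map on $\mathcal U$ whose $j$-th component is
\[
\Phi(a,\xi)_j=\Big(a_j+\eta(x_j)-s_j,\ \
\xi_j+H^{-1}\re\big(\bar s_jD\eta(x_j)\big)\Big).
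\]
By the last estimates, $\Phi(a,\xi)_j=(-s_j+O(\theta),O(\theta))$. For small
$\theta$ the map $\Phi$ therefore sends $\mathcal U$ into itself, and it has a
fixed point by Brouwer's theorem. At this point $\eta(x_j)=s_j$ and
$\re(\bar s_j\nabla\eta(x_j))=0$. Moreover, $a_j=-s_j+O(\theta)$ and
$\xi_j=O(\theta)$, so that $L_j=s_jk(\cdot-x_j)+O(\theta)$. By \eqref{eq:exp},
$\eta$ satisfies the Local Profile Condition for $(\{x_j\},s)$ with kernel $k$ and
tolerance $C\theta$.

We now fix $\alpha,\lambda_0,C_0$ so that all the smallness requirements above
hold, $C\theta\le c_*$ and $3N\Delta/4\ge1/c_*$. By Theorem~\ref{thm:profile},
$\eta$ is a semidefinite certificate. The Gram matrix of the vectors
$K\delta_{x_j}$ has entries $k(x_i-x_j)$. Its diagonal entries equal one and its
off-diagonal row sums are at most $C\gamma<1$, so these vectors are linearly
independent. Proposition~\ref{prop:opt}(b) gives the assertions on the two
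problems. The error bounds hold because $(a,\xi)\in\mathcal U$.
\end{proof}

\begin{remark}
The region \eqref{eq:noise} contains the low-noise region
$\|w\|_Y\le\alpha\lambda$, $0<\lambda\le\lambda_0\min_j|c_j^0|$, of the kind used
in \cite{DP,CDG}. In those results the constants depend on the unknown measure and
a source condition is assumed. Here the constants are uniform, and the certificate
is obtained from separation. Its construction also gives the positions: they are
the points where $|K_*(y-Az)|=\lambda$, with $z$ the solution of \ref{Sl}.
\end{remark}

\begin{remark}
A separation of order $1/N$ is necessary. If $\delta_0-\delta_{te_1}$ solves
\ref{Ph}, then duality provides $\eta\in\cT_N$ with $\|\eta\|_\infty\le1$,
$\eta(0)=1$ and $\eta(te_1)=-1$. By (F1), this forces $|t|\ge1/(\pi N)$.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Low-pass data without noise}

For exact and complete data we are free to choose the certificate, and
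Lemma~\ref{lem:model} already gives an explicit constant.

\begin{theorem}
Let $N\ge2$ and $Ku=\hat u\in\C^\Omega$. Let $u_0$ be a complex measure whose
support is $\Delta$-separated with $\Delta\ge\sqrt{8d}/(N-1)$, and let $y=Ku_0$.
Then $u_0$ is the unique solution of \ref{Ph}, and its lift is the unique solution
of \ref{Sh}.
\end{theorem}

\begin{proof}
The hypothesis says that $N\ge M+1$. We may therefore use the kernel
$\kappa(x)=(2d+1)^{-1}(1+2\sum_l\cos2\pi x_l)$ in \eqref{eq:q}, with $s_j$ the
phases of $u_0$. By Lemma~\ref{lem:model}, $q$ is a semidefinite certificate, and
it belongs to the range $\cT_N$ of $K_*$. The vectors $K\delta_{x_j}$ are linearly
independent because the $\varphi_j\in\cT_N$ interpolate the support.
Proposition~\ref{prop:opt}(a) applies.
\end{proof}

\begin{remark}
In the plane the condition reads $\Delta\ge4/(N-1)$. Smaller constants are known
for the infinite-dimensional problem \ref{Ph}, namely $2.38/N$ for real amplitudes
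\cite{CFG} and $1.68/N$ in \cite{Val}. Those results do not show that the
relaxation is exact.
\end{remark}

\subsection{Low-pass data with white noise}

Suppose that we observe $\hat u_0(\omega)+\sigma g_\omega$ for $\omega\in\Omega$,
where the $g_\omega$ are independent standard complex Gaussian variables. Let
$W\equiv1$, and let $y$ be the vector of observations divided by $|\Omega|^{1/2}$.
Then \ref{Sl} is the $d$-dimensional version of atomic norm soft thresholding
\cite{BTR}, with the usual unweighted fidelity term.

\begin{theorem}
There are $C_0,C_1,\lambda_0>0$, depending only on $d$, such that the following
holds. Let $0<\varepsilon<1$ and $N\Delta\ge C_0(1+\log n)^d$, and suppose that
\[
\lambda:=C_1\sigma\sqrt{\log(N/\varepsilon)/N^d}\le\lambda_0\min_j|c_j^0| .
\]
Then all conclusions of Theorem~\ref{thm:main} hold with probability at least
$1-\varepsilon$. In particular, the semidefinite program returns exactly $n$
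spikes, and
\[
|x_j-x_j^0|\le\frac{C_1\sigma\sqrt{\log(N/\varepsilon)}}{|c_j^0|\,N^{1+d/2}} .
\]
\end{theorem}

\begin{proof}
At each point, $K_*w=\sigma|\Omega|^{-1}\sum_\omega g_\omega\chi_\omega$ is a
complex Gaussian variable of variance $\sigma^2/|\Omega|$. By (F2) and a union
bound, $\|K_*w\|_\infty\le C\sigma(\log(N/\varepsilon)/N^d)^{1/2}$ with probability
at least $1-\varepsilon$. Take $C_1=C/\alpha$ and apply Theorem~\ref{thm:main}.
\end{proof}

The Cram\'er--Rao bound for the position of a single spike has order
$\sigma/(|c_j^0|N^{1+d/2})$, so only the logarithmic factor is lost.

\subsection{Random Fourier samples}

Let $0<m\le|\Omega|$. Form $\Lambda\subset\Omega$ by keeping each frequency
independently with probability $m/|\Omega|$, and put
$Ku=(\hat u(\omega))_{\omega\in\Lambda}$. The range of $K_*$ consists of the
polynomials with spectrum in $\Lambda$. For $d=2$, \ref{Sh} is the program used in
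\cite{ChiChen}.

\begin{theorem}
There is $C_2>0$, depending only on $d$, such that the following holds. Let
$u_0=\sum_{j=1}^nc_j\delta_{x_j}$ be a fixed complex measure with
$\Delta$-separated support, let $0<\varepsilon<1$, and suppose that
\[
N\Delta\ge C_2,\qquad m\ge C_2\,n\log(2n)\log(N/\varepsilon).
\]
Let $y=Ku_0$. Then, with probability at least $1-\varepsilon$, $u_0$ is the unique
solution of \ref{Ph}, and its lift is the unique solution of \ref{Sh}.
\end{theorem}

\begin{proof}
We verify the Local Profile Condition by the golfing scheme of \cite{Gross,CP},
which was adapted to continuous dictionaries in \cite{PKP2}. Fix a tapered window,
and let $k$, $E$ and $H$ be as in Section~\ref{sec:main}. Let $0<\theta\le1/2$ be a
small constant depending only on $d$. For large $C_2$, the quantity $\gamma$ in
\eqref{eq:gamma}, computed for the points $x_j$, is at most $\theta$.

Equip $V=(\C\times\C^d)^n$ with the maximum norm. For $v=(a_j,b_j)_j\in V$ and
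$f\in\cT_N$ define
\[
Tv=\sum_j\big[a_jk(\cdot-x_j)-(H^{-1}b_j)\cdot Dk(\cdot-x_j)\big],\qquad
Jf=\big(f(x_j),Df(x_j)\big)_j .
\]
By (F1), $\|Jf\|\le2\pi\|f\|_\infty$. The envelope bound and $\int E\le CN^{-d}$
give
\[
\|JTv-v\|\le C\theta\|v\|,\qquad\|Tv\|_\infty\le C\|v\|,\qquad
\|Tv\|_{L^1}\le CnN^{-d}\|v\| .
\]
In particular, the Fourier coefficients of $Tv$ are bounded by $CnN^{-d}\|v\|$, and
$\|Tv\|_{L^2}^2\le CnN^{-d}\|v\|^2$.

Put $n'=n(d+1)$ and $I=\lceil\log_2(n'/\theta)\rceil$. We realize $\Lambda$ as the
union of independent sets $\Lambda_1,\dots,\Lambda_I$, each of which keeps
frequencies independently with probability
$\varpi=1-(1-m/|\Omega|)^{1/I}\ge m/(I|\Omega|)$. Let
$P_if=\varpi^{-1}\sum_{\omega\in\Lambda_i}\hat f(\omega)\chi_\omega$. For fixed $v$
and $x$, the quantity $(P_iTv-Tv)(x)$ is a sum of independent centred variables.
They are bounded by $C(nI/m)\|v\|$ and have total variance at most
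$C(nI/m)\|v\|^2$. Bernstein's concentration inequality and (F2) yield
\begin{equation}\label{eq:conc}
\mathbb P\big(\|P_iTv-Tv\|_\infty>\theta\|v\|\big)
\le CN^d\exp\big(-c\theta^2m/(nI)\big).
\end{equation}

Given $v$, set $v^0=v$ and $v^i=v^{i-1}-JP_iTv^{i-1}$, and define
\[
Xv=\sum_{i=1}^IP_iTv^{i-1}.
\]
The map $X$ is linear, its values have spectrum in $\Lambda$, and $JXv=v-v^I$. Since
$v^{i-1}$ is independent of $\Lambda_i$, we can apply \eqref{eq:conc} to it
conditionally. If the exceptional event occurs at no step, then
$\|v^i\|\le C\theta\|v^{i-1}\|\le\|v^{i-1}\|/2$ for all $i$. Hence
\begin{equation}\label{eq:golf}
\|Xv-Tv\|_\infty\le C\theta\|v\|,\qquad\|v-JXv\|\le2^{-I}\|v\| .
\end{equation}
We have $n\le\Delta^{-d}\le N^d$ and $I\le C_\theta\log(2n)$. For large $C_2$, a
union bound shows that with probability at least $1-\varepsilon$, \eqref{eq:golf}
holds for the $n'$ coordinate vectors of $V$ and for $v_*=(s_j,0)_j$, where
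$s_j=c_j/|c_j|$.

On this event, linearity gives $\|X\|\le Cn'$ and
$\|\mathrm{Id}-JX\|\le n'2^{-I}\le\theta$. Thus $JX$ is invertible, and its inverse
has norm at most $2$. In particular, polynomials with spectrum in $\Lambda$ take
arbitrary values on the support, so the $K\delta_{x_j}$ are linearly independent.
The polynomial
\[
\eta=Xv_*+X(JX)^{-1}(v_*-JXv_*)
\]
belongs to the range of $K_*$. It satisfies $J\eta=v_*$, that is, $\eta(x_j)=s_j$
and $\nabla\eta(x_j)=0$. Moreover,
$\|\eta-Tv_*\|_\infty\le C\theta+Cn'2^{-I}\le C\theta$. If $x_j$ is nearest to $x$,
then $Tv_*(x)=\sum_is_ik(x-x_i)$ differs from $s_jk(x-x_j)$ by at most $C\gamma$.
So $\eta$ satisfies the Local Profile Condition with tolerance $C\theta$. Choosing
$\theta$ small and then $C_2$ large, we conclude by Theorem~\ref{thm:profile} and
Proposition~\ref{prop:opt}(a).
\end{proof}

\section{Conclusions and future perspectives}

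For separated spikes on a torus of any dimension, the lowest-order semidefinite
relaxation has the same solution as the infinite-dimensional problem. This holds
under noise, where the number of atoms is recovered exactly, and under random
subsampling of exact data. Theorem~\ref{thm:profile} does not refer to the forward
operator, so it can be used in other settings where a certificate is controlled in
the uniform norm.

Several questions are left open. Apart from the constant $\sqrt{8d}$, we have not
computed the constants or their growth with $d$. We do not know whether the optimal
separation constants of \ref{Ph} and \ref{Sh} coincide for $d\ge2$, and we have not
treated noise and subsampling together. Finally, Lemma~\ref{lem:first} uses the
fact that multiplication by a character preserves $\|\cdot\|_\ell$. A substitute
for this step would be needed to reach other algebraic sets of extreme points, such
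as spheres, within the general framework of \cite{CDG}.

\begin{thebibliography}{99}\small
\bibitem{BR} F. Bach and A. Rudi. Exponential convergence of sum-of-squares
hierarchies for trigonometric polynomials. \emph{SIAM J. Optim.} 33, 2023.
\bibitem{BKL} C. Baiocchi, V. Komornik and P. Loreti. Ingham type theorems and
applications to control theory. \emph{Boll. Unione Mat. Ital. B} (8) 2, 1999.
\bibitem{BTR} B. N. Bhaskar, G. Tang and B. Recht. Atomic norm denoising with
applications to line spectral estimation. \emph{IEEE Trans. Signal Process.} 61, 2013.
\bibitem{BHMT} G. Brassard, P. H{\o}yer, M. Mosca and A. Tapp. Quantum amplitude
amplification and estimation. \emph{Contemp. Math.} 305, 2002.
\bibitem{CFG} E. J. Cand\`es and C. Fernandez-Granda. Towards a mathematical theory
of super-resolution. \emph{Comm. Pure Appl. Math.} 67, 2014.
\bibitem{CP} E. J. Cand\`es and Y. Plan. A probabilistic and RIPless theory of
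compressed sensing. \emph{IEEE Trans. Inform. Theory} 57, 2011.
\bibitem{CDG} M. Carioni and L. Del Grande. A general theory for exact sparse
representation recovery in convex optimization. arXiv preprint, 2023.
\bibitem{CDP} P. Catala, V. Duval and G. Peyr\'e. A low-rank approach to
off-the-grid sparse superresolution. \emph{SIAM J. Imaging Sci.} 12, 2019.
\bibitem{ChenChi} Y. Chen and Y. Chi. Robust spectral compressed sensing via
structured matrix completion. \emph{IEEE Trans. Inform. Theory} 60, 2014.
\bibitem{ChiChen} Y. Chi and Y. Chen. Compressive two-dimensional harmonic retrieval
via atomic norm minimization. \emph{IEEE Trans. Signal Process.} 63, 2015.
\bibitem{Cosse} A. Cosse. Compressed super-resolution I: maximal rank
sum-of-squares. arXiv:2001.01644.
\bibitem{CF} R. E. Curto and L. A. Fialkow. Solution of the truncated complex moment
problem for flat data. \emph{Mem. Amer. Math. Soc.} 119, 1996.
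\bibitem{DGHL} Y. De Castro, F. Gamboa, D. Henrion and J.-B. Lasserre. Exact
solutions to super resolution on semi-algebraic domains in higher dimensions.
\emph{IEEE Trans. Inform. Theory} 63, 2017.
\bibitem{DP} V. Duval and G. Peyr\'e. Exact support recovery for sparse spikes
deconvolution. \emph{Found. Comput. Math.} 15, 2015.
\bibitem{FF} K. Fang and H. Fawzi. The sum-of-squares hierarchy on the sphere and
applications in quantum information theory. \emph{Math. Program.} 190, 2021.
\bibitem{Gross} D. Gross. Recovering low-rank matrices from few coefficients in any
basis. \emph{IEEE Trans. Inform. Theory} 57, 2011.
\bibitem{LT} Q. Li and G. Tang. Approximate support recovery of atomic line spectral
estimation: a tale of resolution and precision. \emph{Appl. Comput. Harmon. Anal.}
48, 2020.
\bibitem{Nie} J. Nie. Optimality conditions and finite convergence of Lasserre's
hierarchy. \emph{Math. Program.} 146, 2014.
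\bibitem{PKP1} C. Poon, N. Keriven and G. Peyr\'e. Support localization and the
Fisher metric for off-the-grid sparse regularization. \emph{AISTATS}, 2019.
\bibitem{PKP2} C. Poon, N. Keriven and G. Peyr\'e. The geometry of off-the-grid
compressed sensing. \emph{Found. Comput. Math.} 23, 2023.
\bibitem{Rudin} W. Rudin. The extension problem for positive-definite functions.
\emph{Illinois J. Math.} 7, 1963.
\bibitem{TBSR} G. Tang, B. N. Bhaskar, P. Shah and B. Recht. Compressed sensing off
the grid. \emph{IEEE Trans. Inform. Theory} 59, 2013.
\bibitem{Val} I. Valiulahi, S. Daei, F. Haddadi and F. Parvaresh. Two-dimensional
super-resolution via convex relaxation. \emph{IEEE Trans. Signal Process.} 67, 2019.
\bibitem{Xu} W. Xu, J.-F. Cai, K. V. Mishra, M. Cho and A. Kruger. Precise
semidefinite programming formulation of atomic norm minimization for recovering
$d$-dimensional ($d\ge2$) off-the-grid frequencies. arXiv:1312.0485.
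\bibitem{YXS} Z. Yang, L. Xie and P. Stoica. Vandermonde decomposition of multilevel
Toeplitz matrices with application to multidimensional super-resolution.
\emph{IEEE Trans. Inform. Theory} 62, 2016.
\bibitem{ZG} Y. Zhao and T. Gan. Sharp degree bounds for Putinar certificates in
terms of the positivity margin via analytic sums of squares. arXiv:2610.26976.
\end{thebibliography}

\appendix
\section{Complements to Sections \ref{sec:main} and \ref{sec:ex}}

\begin{lemma}\label{lem:app}
Let $W$ be a window, and let $k$ and $E$ be as in Section~\ref{sec:main}.
\begin{itemize}
\item[(a)] $|k|+|Dk|+|D^2k|\le CE$.
\item[(b)] The kernel $k$ is $\beta$-admissible for some $\beta=\beta(d,W)$. If
$\beta N\ge1$, then $cI\preceq-D^2k(0)\preceq CI$.
\item[(c)] If $\{x_1,\dots,x_n\}$ is $\Delta$-separated and $N\Delta\ge4$, then for
every $x$,
\[
\sum_{j:\,|x-x_j|\ge\Delta/4}E(x-x_j)\le
\begin{cases}C(N\Delta)^{-d-1}&\text{if $W$ is tapered},\\
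C(1+\log n)^d/(N\Delta)&\text{otherwise}.\end{cases}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $W$ is bounded, and bounded below near zero, the denominator in \eqref{eq:K}
is comparable to $N^d$.

(a) Each component of $k$, $Dk$ or $D^2k$ is a bounded multiple of
$f=N^{-d}\sum_{\omega\in\Omega}g(\omega/N)\chi_\omega$, where $g$ is $W$ times a
monomial. Multiplication by $1-\chi_{e_l}$ takes a first difference of the
coefficients, extended by zero, in direction $l$. Moreover,
$|1-\chi_{e_l}(x)|\ge4\operatorname{dist}(x_l,\Z)$.

If $W$ is tapered, differences of order $d+1$ of $g(\omega/N)$ are $O(N^{-d-1})$.
Hence $|(1-\chi_{e_l})^{d+1}f|\le CN^{-d-1}$ for each $l$. Together with $|f|\le C$,
this gives $|f|\le CE$.

In general, let $\mathcal J\subset\{1,\dots,d\}$ and take one difference in each
direction $l\in\mathcal J$. For each such $l$ there are two cases. Either
$\omega_l$ is one of two boundary values, which saves a factor $N$ in the number of
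terms, or the difference is interior, which saves a factor $N$ in their size by the
boundedness of the mixed derivatives of $g$. Thus
$|f\prod_{l\in\mathcal J}(1-\chi_{e_l})|\le CN^{-\#\mathcal J}$. Choosing
$\mathcal J=\{l:N\operatorname{dist}(x_l,\Z)\ge1\}$ gives $|f(x)|\le CE(x)$.

(b) The bounds on $\hat k$ follow from the first sentence of the proof. The decay
follows from (a), since $E(x)\le(1+N|x|)^{-1}$. Finally,
$-D^2k(0)=4\pi^2N^{-2}\sum_\omega\hat k(\omega)\,\omega\omega^{\mathsf T}$. This
matrix is bounded, and the terms with $|\omega|\le\beta N$ give the lower bound.

(c) At most $C2^{id}$ of the points satisfy
$2^i\Delta/4\le|x-x_j|<2^{i+1}\Delta/4$. Summing over $i\ge0$ proves the tapered
case. In the other case, associate with $x_j$ the vector $\nu$ with entries
$\nu_l=\lfloor4\operatorname{dist}((x-x_j)_l,\Z)/\Delta\rfloor$. By separation, each
vector arises from at most $2^d$ points. For the points in the sum $\nu\ne0$, and
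therefore
\[
E(x-x_j)\le\frac4{N\Delta}\prod_l\frac1{\max(1,\nu_l)} .
\]
The sum of these products over all $\nu$ with $|\nu|\le n$ is at most
$(2+\log n)^d$. Each of the remaining points, of which there are at most $n$, has
product at most $1/n$.
\end{proof}

\end{document}
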